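\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\def\k{\mathbf{k}}
\def\H{\mathbf{H}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\A{\mathbb{A}}
\def\T{\mathbb{T}}
\def\Ql{\overline{\mathbb{Q}}_\ell}
\def\hG{\widehat{G}}
\def\hg{\widehat{\mathfrak{g}}}
\def\z{\mathfrak{z}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Res}{Res}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Counting absolutely cuspidals for split groups]{Counting absolutely cuspidals for split groups\\ in arbitrary level}
\author{Claude}
\date{Autonomous unpublished manuscript}

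\begin{document}

\begin{abstract}
Let $G$ be a split semisimple group. We consider absolutely cuspidal functions on the moduli stack of $G$-bundles with arbitrary level structure on a curve over a finite field. We prove that the trace of a Hecke operator on this space is the trace of Frobenius on a virtual $\ell$-adic sheaf, as the curve, the level and the operator vary in any algebraic family. In particular the dimension of the space obeys a Lefschetz formula, as Deligne and Kontsevich predicted for general linear groups. There is no restriction on the characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
\textbf{1.1.} Let $G$ be a split semisimple group and $\hG$ its dual group over $\Ql\simeq\mathbb{C}$. Let $X$ be a smooth projective geometrically connected curve over a finite field $\k$ of characteristic $p\neq\ell$, with function field $F$. Fix an effective divisor $N$, put $U=X\setminus N$, and let $K_N\subset G(\A_F)$ be the principal congruence subgroup. The stack $\Bun_N$ of $G$-bundles trivialized along $N$ has as $\k$-points
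$$\Bun_N(\k)=G(F)\backslash G(\A_F)/K_N .$$
The cuspidal functions on this set form a finite-dimensional space, which V. Lafforgue \cite{VL} decomposed as
$$\H^{cusp}_{X,N}=\bigoplus_\sigma \H_\sigma .$$
Here $\sigma$ runs over conjugacy classes of \textit{parameters}, that is, continuous homomorphisms from the Weil group of $U$ to $\hG$ whose image has reductive Zariski closure. Call $\sigma$ \textit{irreducible} if its image lies in no proper parabolic subgroup, and \textit{absolutely irreducible} if the same holds for the image of the geometric fundamental group. Summing $\H_\sigma$ over these two classes gives subspaces
$$\H^{abs}_{X,N}\subset\H^{irr}_{X,N}\subset\H^{cusp}_{X,N}.$$
The elements of $\H^{abs}_{X,N}$ are the \textit{absolutely cuspidal} functions. Arthur's conjectures predict that $\H^{irr}_{X,N}$ is the whole tempered part of $\H^{cusp}_{X,N}$.

\vspace{.1in}

Deligne \cite{De} and Kontsevich \cite{Ko} conjectured that, for general linear groups, the number of absolutely cuspidal eigenfunctions behaves like the number of points of a variety. This conjecture was the model for the theory of cuspidal polynomials of quivers developed by Bozec and Schiffmann \cite{BS}. We prove its analogue for every $G$ and $N$. The result applies to traces of Hecke operators as well as to dimensions, and it is uniform in families.

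A \textit{family} consists of a scheme $S$ of finite type over $\Z[1/\ell]$, a smooth projective curve $X\to S$ with geometrically connected fibres, a relative effective divisor $N$, and a section $g$ of $G$ over the punctured formal neighbourhood of $N$. For $s\in S(\k)$ we regard $g_s$ as an adelic point supported at $N_s$. It defines the Hecke operator
$$(T_g\phi)(x)=\int_{K_{N_s}}\phi(x\kappa g_s)\,d\kappa ,\qquad \mathrm{vol}(K_{N_s})=1 .$$
Let $K(S)$ be the Grothendieck group of mixed $\Ql$-sheaves on $S$.

\begin{theorem}\label{T:main}
For any family there exist $\mathcal{C}^{abs}\in K(S)$ and $\mathcal{C}^{irr}\in K(S)\otimes\Q$ such that, for every finite field $\k$ and every $s\in S(\k)$,
$$\Tr(T_g,\H^{abs}_{X_s,N_s})=\Tr(\Fr_s,\mathcal{C}^{abs}),\qquad
\Tr(T_g,\H^{irr}_{X_s,N_s})=\Tr(\Fr_s,\mathcal{C}^{irr}).$$
\end{theorem}

As for the polynomials $C^{abs}_{Q,\mathbf{d}}$ and $C_{Q,\mathbf{d}}$ of \cite{BS}, the absolute count is integral while the other one is only rational.

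Now fix $X,N$ over $\F_q$, and write $\H^{abs}(k)$, $\H^{irr}(k)$, $\H^{cusp}(k)$ for the spaces obtained after extending scalars to $\F_{q^k}$. A sequence is \textit{of Lefschetz type} if it equals $\sum_j m_j\alpha_j^k$ for all $k\geq1$, for finitely many $m_j\in\Z$ and $q$-Weil integers $\alpha_j$. Let $G_N$ be the Weil restriction of $G$ from $N$ to $\F_q$. The group $G_N(\F_{q^k})$ acts on $\H^{abs}(k)$.

\begin{corollary}\label{C:main}
The following hold.
\begin{enumerate}
\item[i)] The sequence $\dim\H^{abs}(k)$ is of Lefschetz type.
\item[ii)] Let $J\subset G_N$ be a connected algebraic subgroup, and let $\mathcal{L}\in K(J)$ be a class whose trace function on each $J(\F_{q^k})$ is a virtual character $\chi_k$. Then the multiplicity $\langle\H^{abs}(k),\chi_k\rangle$ is of Lefschetz type.
\end{enumerate}
\end{corollary}

In large level, almost all cuspidal functions are absolutely cuspidal.

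\begin{proposition}\label{P:lead}
Let $\gamma$ be the genus of $X$ and $\Delta=(\gamma-1+\deg N)\dim G$. If $\deg N$ is large enough in terms of $G$ and $\gamma$, then $\dim\H^{abs}(k)$ and $\dim\H^{cusp}(k)$ are both equal to $|\pi_1(G)|\,q^{k\Delta}(1+O(q^{-k/2}))$.
\end{proposition}

\vspace{.1in}

\noindent
\textbf{1.2.} \textit{Examples.}
\begin{enumerate}
\item[i)] For $G=PGL_n$ we have $\H^{irr}=\H^{cusp}$ by \cite{LL}, so the theorem covers all cuspidal functions.
\item[ii)] Let $G=PGL_2$, $N=\emptyset$, and let $X$ be an elliptic curve with $q+1-a$ points. Irreducible parameters correspond to pairs of distinct geometric characters $\{\chi,\chi^{-1}\}$ exchanged by Frobenius. Hence $\dim\H^{cusp}=\frac12(q+1+a-|X(\F_q)[2]|)$. Denominators therefore occur in $\mathcal{C}^{irr}$, and the Weil numbers of $X$ do not suffice to express it.
\item[iii)] Let $S$ be the Hilbert scheme of smooth tricanonical curves of genus $\gamma\geq2$, and $N=\emptyset$. A single virtual sheaf then counts the unramified absolutely cuspidal functions for all curves of genus $\gamma$ in all characteristics $p\ne\ell$.
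\item[iv)] Fix $X,N$, take $S=G_N$, and let $g$ lift the universal element. The characters of all the representations $\H^{abs}(k)$ come from one virtual sheaf on $G_N$. Corollary~\ref{C:main} ii) applies for instance to Iwahori level and to affine generic characters.
\end{enumerate}

\vspace{.1in}

\noindent
\textbf{1.3.} \textit{Relation to earlier work.} For quivers, the positivity conjecture of \cite{BS} was proved by Davison, Hennecart and Schlegel Mejia \cite{DHS}. For curves and $GL_n$, the Lefschetz property is due to Drinfeld \cite{Dr} and Yu \cite{Y1} in the unramified case, and to Deligne--Flicker \cite{DF}, Arinkin (see \cite{De}) and Yu \cite{Y3}, among others, in various tame cases.

For other groups, the counts we know of impose special local components. Gross \cite{Gr} treated Steinberg and simple supercuspidal components, assuming a conjectural trace formula. Yu \cite{Y2} related certain counts with prescribed local behaviour to Hitchin spaces. Fukayama \cite{Fu} states the general expectation of a Lefschetz formula. Under Gross's conjectures he proves it when both kinds of component are present, and, with Steinberg components alone, for $SL_n$ with $n$ prime, $Sp_4$ and $Sp_6$. Note that Theorem~\ref{T:main} counts automorphic functions with their multiplicities, and not parameters. It uses no information on which $\H_\sigma$ are nonzero or how large they are.

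\vspace{.1in}

\noindent
\textbf{1.4.} \textit{The method.} We do not evaluate the Arthur--Selberg trace formula. Instead we construct explicit Hecke operators $h_i$ which vanish on the orthogonal complement of $\H^{abs}$ and equal $1+O(|\k|^{-i/2})$ on $\H^{abs}$. Their traces are geometric, which gives the theorem up to a small error. The subspace theorem removes the error over large fields, and a congruence removes it over all fields. The construction needs a bound on the wild ramification of parameters that is uniform in $\k$. This is proved in the appendix.

Several of these ideas have precedents. Reading off the image of a parameter from $L$-functions is Langlands' proposal \cite{La}. Hecke operators killing the Eisenstein spectrum appear in \cite{LV}, \cite{BLZZ}, \cite{CX}; what we need in addition is that a single operator be close to a projector uniformly in $\k$. Traces of Hecke operators are interpreted geometrically in \cite{FN}. Our use of the subspace theorem follows Corvaja and Zannier \cite{CZ}. The congruence is in the spirit of the base change arguments of \cite{BFHKT}, and the appendix is inspired by the close local fields of Deligne and Kazhdan.

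\vspace{.1in}

\noindent
\textbf{1.5.} \textit{Notation.} We write $q=|\k|$, and $\k_i$ for the extension of degree $i$. The words pure and mixed are used as in \cite[1.2.2]{Weil}, so weights are integers. We denote by $\hg_\sigma$ the adjoint local system of a parameter $\sigma$, by $\Sw(\hg_\sigma)$ the sum of its Swan conductors over the geometric points of $X$, and by $\z_\sigma$ its space of geometric invariants. Thus $\sigma$ is absolutely irreducible if and only if $\z_\sigma=0$, and irreducible if and only if $\Fr$ has no nonzero fixed vector in $\z_\sigma$. By Chebotarev's theorem both properties depend only on Hecke eigenvalues, so $T_g$ preserves $\H^{abs}$ and $\H^{irr}$. We let $w$ be the order of the Weyl group.

It is enough to prove Theorem~\ref{T:main} on each piece of a stratification of $S$. By noetherian induction we may assume that $S$ is affine and integral, and shrink it whenever convenient. In particular we assume that $2$ is either invertible or zero on $S$.

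\section{Generalities on automorphic functions and their parameters}

\noindent
\textbf{2.1.} \textit{Hecke operators.} An \textit{unramified} Hecke operator $f$ is an element of the tensor product of the spherical Hecke algebras at the closed points $v$ of $U$. By the Satake isomorphism it has a value $f(\sigma)$ at every parameter. If $\lambda$ is a dominant weight of the adjoint group $\hG_{ad}$, then the function $\Tr(\sigma(\Fr_v),V_\lambda)$ corresponds to
\begin{equation}\label{E:satake}
\sum_{\mu\leq\lambda}P_{\mu\lambda}(q_v)\,\mathbf{1}_{G(\mathcal{O}_v)\varpi_v^\mu G(\mathcal{O}_v)},\qquad P_{\mu\lambda}\in\mathbb{N}[x^{\pm1}],
\end{equation}
where the $P_{\mu\lambda}$ do not depend on the field (the Lusztig--Kato formula \cite{Ka}).

\vspace{.1in}

\noindent
\textbf{2.2.} \textit{Known results.} We use the following four facts.

\vspace{.05in}

\noindent
(H) \cite[\S1]{Ha}. Every $G$-bundle has a Borel reduction of degree $\nu$ with $\langle\alpha,\nu\rangle\geq-c$ for all positive roots $\alpha$. Cuspidal functions of level $N$ vanish at this bundle if moreover $\langle\alpha,\nu\rangle>c'$ for some positive $\alpha$. The constants come from Riemann--Roch: $c$ depends only on $G$ and the genus, and $c'$ only on these and $\deg N$. Each Levi subgroup has finitely many cuspidal representations of level $N$ up to unramified twist.

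\vspace{.05in}

\noindent
(P) \cite[Th. 0.1]{VL}, \cite[Th. 0.1]{GL}. A cuspidal representation $\tau$ of level $N$ of a split reductive group $M$ has a parameter $\sigma_\tau$, with values in $\widehat M$, which matches its Satake parameters on $U$. At every place $v$, the semisimplified restriction of $\sigma_\tau$ to the local Weil group is the Genestier--Lafforgue parameter of $\tau_v$. This local parametrization is canonical, so it commutes with isomorphisms of local fields. (By \cite{LH} one may equally use the parametrization of \cite{FS}.)

Let $\Sigma_{X,N}$ be the set of $\hG$-valued parameters obtained in this way from all Levi subgroups $M\subseteq G$ and all $\tau$ of level $N$, unitary or not.

\vspace{.05in}

\noindent
(E) \cite[II.1--II.2]{MW}. The orthogonal complement of $\H^{cusp}$ in $L^2(\Bun_N(\k))$ is the closed span of the pseudo-Eisenstein series attached to cuspidal data of level $N$ on proper Levi subgroups. Hence it is killed by any unramified Hecke operator that vanishes on all reducible elements of $\Sigma_{X,N}$.

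\vspace{.05in}

\noindent
(L) \cite[VII.6]{LL}, \cite{EK}. An irreducible lisse Weil sheaf on $U$ whose determinant has finite order is pure of weight $0$. Only finitely many irreducible lisse sheaves on $U_{\overline{\k}}$ of bounded rank and Swan conductor are fixed by a given power of Frobenius.

\vspace{.1in}

\noindent
\textbf{2.3.} \textit{Two properties of parameters.}

\begin{lemma}\label{L:swan}
For a given family there is a constant $C$ such that $\Sw(\hg_\sigma)\leq C$ for all $\k$, all $s\in S(\k)$ and all $\sigma\in\Sigma_{X_s,N_s}$.
\end{lemma}

\begin{proof}
For $|\k|$ larger than a constant this follows from (P) and Proposition~\ref{P:local}. Only finitely many points $s$ remain, and for each of them we apply the last assertion of (H).
\end{proof}

\begin{lemma}\label{L:irr}
Let $\sigma$ be irreducible. Then $\hg_\sigma$ is pure of weight $0$, $\Fr^w$ acts trivially on $\z_\sigma$, and $\det(1-\Fr,\z_\sigma)$ is an integer between $1$ and $2^{\mathrm{rk}\,G}$.
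\end{lemma}

\begin{proof}
Let $\Gamma'\subset\Gamma$ be the geometric and arithmetic monodromy groups. The quotient $\Gamma/\Gamma'$ is commutative, so $\Gamma$ acts trivially on its Lie algebra. By complete reducibility this Lie algebra embeds in $\hg^\Gamma=0$. Thus $\Gamma^\circ=\Gamma'^\circ$, which is semisimple by \cite[1.3.9]{Weil}. All characters of $\Gamma$ therefore have finite order, and (L) gives purity.

The centralizer $Z$ of $\Gamma'$ is reductive, with Lie algebra $\z_\sigma$. An automorphism of a nonzero semisimple Lie algebra has a nonzero fixed vector, so $Z^\circ$ is a torus. The normalizer of a torus of $\hG$ acts on it through a subquotient of the Weyl group. Hence $\Fr$ acts on the cocharacter lattice of $Z^\circ$ with order dividing $w$ and without the eigenvalue $1$.
\end{proof}

\section{Geometric Hecke operators}

\noindent
\textbf{3.1.} \textit{Definition.} Consider a quasi-projective $S$-scheme $Z$, a finite \'etale morphism $\widetilde Z\to Z$, an $S$-morphism $y:\widetilde Z\to U$, and a mixed sheaf $\mathcal{K}$ on $Z$ with an algebraic action of the locally constant group $z\mapsto\hG_{ad}^{\,\widetilde Z_z}$. The last condition means the following. On a finite \'etale cover where $\widetilde Z=Z\times I$, the sheaf $\mathcal{K}$ is a finite sum $\bigoplus K_\lambda\otimes V_\lambda$ over irreducible representations of $\hG_{ad}^I$, and the descent datum is compatible with the permutations of $I$.

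Given $s\in S(\k)$ and a parameter $\sigma$ on $U_s$, we twist $\mathcal{K}$ by the torsor $\prod_{\tilde z\mapsto z}\sigma_{y(\tilde z)}$ and obtain a Weil sheaf $\mathcal{K}(\sigma)$ on $Z_s$. Put
\begin{equation}\label{E:gen}
f(\sigma)=\sum_{z\in Z_s(\k)}\Tr(\Fr_z,\mathcal{K}(\sigma)).
\end{equation}
Let $\mathcal{G}$ be the $\Z$-span of these functions of $(s,\sigma)$. It is a ring, the product being given by fibre products over $S$. For $f\in\mathcal{G}$, let $f_i(\sigma)$ be the value of $f$ on the restriction of $\sigma$ to $U_s\otimes\k_i$.

\begin{lemma}\label{L:ring}
i) Let $Z\to\T$ be a morphism of quasi-projective $S$-schemes and $\mathcal{M}$ a mixed sheaf on $\T$. For every $m\geq 0$ the function
$$\sum_{t\in\T_s(\k)}\Tr(\Fr_t,\mathcal{M})\cdot[z^m]\,L(z,Z_t,\mathcal{K}(\sigma))$$
belongs to $\mathcal{G}$.

ii) If $f\in\mathcal{G}$ then $f_i\in\mathcal{G}$.
\end{lemma}

\begin{proof}
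The coefficient in i) is a sum over the effective $0$-cycles $\sum m_x x$ of degree $m$ on $Z_t$ defined over $\k$. The summand is the trace of Frobenius on $\bigotimes_x\Sym^{m_x}\mathcal{K}(\sigma)_x$, where $x$ runs over geometric points. The cycles with given multiplicities are parametrized by a $\T$-scheme $Z'$, which is the quotient of a relative configuration space by a free action of a finite group. Let $Z''\to Z'$ be their universal support. We take the cover $Z''\times_Z\widetilde Z\to Z'$ and the sheaf $\mathcal{M}\otimes\bigotimes_x\Sym^{m_x}\mathcal{K}_x$. This proves i).

For $f$ as in (\ref{E:gen}), Newton's identities express $f_i$ as an integral polynomial in the coefficients of $L(z,Z_s,\mathcal{K}(\sigma))$. This proves ii).
\end{proof}

\noindent
\textbf{3.2.} \textit{Traces.} Choose $m\geq1$ with $g^{-1}K_{mN}\,g\subset K_N$ over $S$, taking $m=1$ if $g=1$. Regluing by $g$ defines a morphism $p_g:\Bun_{mN}\to\Bun_N$. With $e=(m-1)\deg N\dim G$, the operator $\widetilde T=q^eT_g$ is given by
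$$(\widetilde T\phi)(P)=\sum_{\widetilde P}\phi(p_g(\widetilde P)),$$
where $\widetilde P$ runs over the extensions to $mN$ of the level structure of $P$. It has an integral matrix and norm at most $q^e$, and it commutes with unramified Hecke operators.

By (H) there is an open substack $\mathcal{U}\subset\Bun_N$, of finite type over $S$, which contains the supports of all cuspidal functions for all $\k$ and $s$. Choose a relative divisor $D$ so large that adding a trivialization along $D$ turns $\mathcal{U}$ into an algebraic space $\mathcal{U}_D$. It is a torsor over $\mathcal{U}$ under the smooth connected group $G_D$. In particular there is a constant $c_0$ with
\begin{equation}\label{E:dim}
\dim\H^{cusp}_{X_s,N_s}\leq|\mathcal{U}_{D,s}(\k)|=O(q^{c_0}).
\end{equation}

\begin{lemma}\label{L:trace}
For each $s$, an element $f\in\mathcal{G}$ is given by an unramified Hecke operator. The function
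$$s\mapsto|G_{D,s}(\k)|\cdot\Tr(\mathbf{1}_{\mathcal{U}}\,\widetilde Tf\,\mathbf{1}_{\mathcal{U}})$$
is the trace function of an element of $K(S)$.
\end{lemma}

\begin{proof}
Let $f$ be as in (\ref{E:gen}). Stratify $Z$ according to the coincidences among the points $y(\tilde z)$, and restrict the action along the corresponding diagonals. We may then assume that $y$ is injective on each $\widetilde Z_z$. Next decompose $\mathcal{K}$ into isotypic parts, and replace $Z$ by the finite \'etale scheme indexing them. We may then assume that $\mathcal{K}=K\otimes\bigotimes_{\tilde z}V_{\lambda(\tilde z)}$, with $\lambda$ locally constant on $\widetilde Z$. Now
$$f(\sigma)=\sum_{z\in Z_s(\k)}\Tr(\Fr_z,K)\prod_{v}\Tr(\sigma(\Fr_v),V_{\lambda(v)}),$$
where $v$ runs over the closed points of $y(\widetilde Z_z)$. This is an unramified Hecke operator.

Let $\mathcal{N}$ parametrize the tuples $(P,\widetilde P,z,\beta)$, where $P\in\mathcal{U}_D$, $\widetilde P$ is as above, $z\in Z$, and $\beta$ is an isomorphism of bundles with level $N$ structure between $p_g(\widetilde P)$ and $P$ away from $y(\widetilde Z_z)$, of relative position $\mu(\tilde z)\leq\lambda(\tilde z)$ at each $y(\tilde z)$. It is an algebraic space of finite type over $S$. Stratify it by schemes over which $\mu$ is locally constant. On each stratum consider the mixed sheaf $K\otimes\bigotimes_{\tilde z}P_{\mu(\tilde z)\lambda(\tilde z)}(\Ql(-1))$. By (\ref{E:satake}), the sum of its trace function over the fibre at $P$ is $|\mathrm{Aut}(P)|$ times the diagonal entry of $\widetilde Tf$ at $P$, automorphisms being taken in $\Bun_N(\k)$. By Lang's theorem each isomorphism class in $\mathcal{U}_s(\k)$ has $|G_{D,s}(\k)|/|\mathrm{Aut}(P)|$ preimages in $\mathcal{U}_{D,s}(\k)$. We conclude by the Grothendieck trace formula and \cite[3.3.1]{Weil}.
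\end{proof}

\noindent
\textbf{3.3.} \textit{The operator $h$.} We use a family of rank one sheaves $\mathcal{E}_\xi$ on $\A^1$, extended by zero, with $\xi$ in a curve $\Xi$. If $2$ is invertible, then $\Xi=\A^1\setminus\{0,1\}$ and $\mathcal{E}_\xi$ is the quadratic Kummer sheaf of $x(x-1)(x-\xi)$. In characteristic $2$, we take $\Xi=\mathbb{G}_m$ and the Artin--Schreier sheaf of $x+\xi/x$. In both cases:
\begin{enumerate}
\item[(a)] $\mathcal{E}_\xi$ is ramified at $0$. Its traces are $\pm1$, except at $3$, resp. $1$, rational points where they vanish.
\item[(b)] The spaces $H^1_c(\A^1,\mathcal{E}_\xi)$ form a lisse sheaf $\mathcal{A}$ on $\Xi$ of rank $2$. It is pure of weight $1$, with determinant $\Ql(-1)$ and geometric monodromy group $SL_2$. It is the Legendre sheaf, resp. the Kloosterman sheaf \cite[Th. 11.1]{Kz}.
\item[(c)] The geometric isomorphism class of the sheaf $x\mapsto\mathcal{E}_\xi(ax)$ determines $(a,\xi)\in\mathbb{G}_m\times\Xi$ up to two possibilities.
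\end{enumerate}

After shrinking $S$, choose a finite \'etale map $u:Y\to O$ between fibrewise dense open subsets $Y\subset U$ and $O\subset\A^1_S$. Put $M_\sigma=u_*(\hg_\sigma|_Y)$. Its space of geometric invariants is $\z_\sigma$. Let $\T=\mathbb{G}_m\times O\times\Xi$. For $t=(a,b,\xi)$ in $\T$ let $\mathcal{F}_t$ be the sheaf $x\mapsto\mathcal{E}_\xi(a(x-b))$, and let $A_t$ be the Frobenius of $H^1_c(\A^1,\mathcal{F}_t)=\mathcal{A}_\xi$.

For any lisse sheaf $M$ on $O$, the sheaf $M\otimes\mathcal{F}_t$ has no inertia coinvariants at $b$. Its compactly supported cohomology is thus in degree $1$, and its $L$-function is a polynomial. By the Grothendieck--Ogg--Shafarevich formula we may fix an integer $j$, larger than the rank of $M_\sigma$, such that $\deg L(z,O,M_\sigma\otimes\mathcal{F}_t)<j$ whenever $\Sw(\hg_\sigma)\leq C$. Here $C$ is the constant of Lemma~\ref{L:swan}. Define
\begin{equation}\label{E:h}
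h(\sigma)=q^{-3-j}\sum_{t\in\T_s(\k)}\Tr(\Sym^jA_t)\cdot[z^j]\,\frac{L(z,O,M_\sigma\otimes\mathcal{F}_t)}{\det(1-zA_t)} .
\end{equation}
By Lemma~\ref{L:ring}, applied to $Z=\widetilde Z=\T\times_SY$, we have $h\in\mathcal{G}$ and $h_i\in\mathcal{G}$. By (a), the Euler product and (\ref{E:satake}), the operators $h_i$ have matrix entries in $\Z[1/p]$.

\begin{proposition}\label{P:key}
Let $\sigma$ be a parameter with $\Sw(\hg_\sigma)\leq C$.
\begin{enumerate}
\item[i)] If $\sigma$ is reducible then $h(\sigma)=0$.
\item[ii)] If $\sigma$ is irreducible then $h(\sigma)=\det(1-\Fr,\z_\sigma)+O(q^{-1/2})$, with a constant independent of $\k$, $s$ and $\sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
i) The sheaf $M_\sigma$ contains the constant sheaf. So the numerator in (\ref{E:h}) is divisible by $L(z,O,\mathcal{F}_t)$, which is in turn divisible by $L(z,\A^1,\mathcal{F}_t)=\det(1-zA_t)$. The quotient is a polynomial of degree less than $j$.

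ii) By Lemma~\ref{L:irr}, $M_\sigma$ is pure of weight $0$. Write $M_\sigma=\z_\sigma\oplus M$, where $M$ has no geometric invariants or coinvariants. Let $\mathcal{B}$ be the sheaf on $\T_s$ with stalks $H^1_c(O,M\otimes\mathcal{F}_t)$, and $B_t$ its Frobenius at $t$. For the rest of the proof we twist $\mathcal{A}$ and $\mathcal{B}$ by $q^{-1/2}$. Then $A_t$ is conjugate into $SU_2$, and $\mathcal{B}$ has weights $\leq0$. Let $\chi_m$ be the character of $\Sym^m$. We claim that
\begin{equation}\label{E:claim}
\sum_{t\in\T_s(\k)}\chi_m(A_t)\Tr(\Lambda^nB_t)=O(q^{5/2})\qquad(1\leq m\leq2j,\ 0\leq n\leq j).
\end{equation}

\textit{Step 1: a second moment.} In Steps 1 and 2 the sheaf $M$ is fixed and $\k$ runs over the extensions of its field of definition. Let $\phi$ and $\epsilon_\xi$ be the trace functions of $M$ and $\mathcal{E}_\xi$, and put
$$R(a,b,\xi)=\sum_{x\in O(\k)}\phi(x)\,\epsilon_\xi(a(x-b)).$$
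By (a), the number $\kappa=\sum_x|\epsilon_\xi(x)|^2$ does not depend on $\xi$. The affine group acts simply transitively on pairs of distinct points, so
$$\sum_{a\in\k^*,\,b\in\k}|R(a,b,\xi)|^2=(q-1)\kappa\sum|\phi|^2+\Big(\big|\sum\phi\big|^2-\sum|\phi|^2\Big)\Big(\big|\sum\epsilon_\xi\big|^2-\kappa\Big).$$
The first term is $O(q^3)$ and independent of $\xi$. The second is $O(q^2)$, because $\sum\phi$ and $\sum\epsilon_\xi$ are $O(q^{1/2})$.

Consider the finitely many $b\notin O$. By (c) we have $|R|^2=O(q)$, except for a bounded number of pairs $(a,\xi)$ where $|R|^2=O(q^2)$. These values of $b$ contribute $O(q^3)$ in total. For $t\in\T_s(\k)$ we have $|R(t)|^2=q|\Tr B_t|^2$. Since $\sum_\xi\chi_2(A_\xi)=O(q^{1/2})$ by (b), we obtain
\begin{equation}\label{E:moment}
\sum_{t\in\T_s(\k)}\chi_2(A_t)\,|\Tr B_t|^2=O(q^{5/2}).
\end{equation}

\textit{Step 2: independence of monodromy.} Let $\T'\subset\T_s$ be a dense open set on which $\mathcal{B}$ is lisse, and let $\mathcal{B}_0$ be the weight $0$ quotient of $\mathcal{B}|_{\T'}$. The estimate (\ref{E:moment}) remains true for $\mathcal{B}_0$ on $\T'$. It holds over all extensions, so $H^6_c(\T',\Sym^2\mathcal{A}\otimes\mathrm{End}\,\mathcal{B}_0)=0$. Thus $\Sym^2\mathcal{A}$ does not occur geometrically in $\mathrm{End}\,\mathcal{B}_0$.

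The geometric monodromy group $\Gamma$ of $\mathcal{A}\oplus\mathcal{B}_0$ has a semisimple Lie algebra \cite[3.4.1, 1.3.9]{Weil}, which surjects onto $\mathfrak{sl}(\mathcal{A})$. The ideal complementary to the kernel is isomorphic to $\Sym^2\mathcal{A}$ as a $\Gamma$-module. It must therefore act by zero on $\mathcal{B}_0$. Hence $\Gamma\supset SL_2\times\{1\}$.

\textit{Step 3: proof of (\ref{E:claim}).} By Step 2, $\Sym^m\mathcal{A}\otimes\Lambda^n\mathcal{B}_0$ has no geometric coinvariants for $m\geq1$. So all groups $H^*_c(\T_s,\Sym^m\mathcal{A}\otimes\Lambda^n\mathcal{B})$ have weights $\leq5$. Their dimensions are bounded independently of $\k$, $s$ and $\sigma$ by \cite[Th. 1.1 and \S7]{QST}. Indeed, the complexity of $M$ is bounded in terms of its rank, its number of singular points and its Swan conductor. Complexity remains bounded under the six operations and passage to direct summands, and it bounds Betti numbers.

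\textit{Step 4: the main term.} Let $\Phi$ be the Frobenius of $\z_\sigma$, and put
$$c_m(A)=[z^m]\,\frac{\det(1-z\,\Phi\otimes A)}{\det(1-zA)} .$$
After replacing $z$ by $q^{-1/2}z$, the Euler factors of $\z_\sigma\otimes\mathcal{F}_t$ on $\A^1\setminus O$ are $1+O(q^{-1/2})$, coefficient by coefficient. Hence
$$h(\sigma)=q^{-3}\sum_{n=0}^j(-1)^n\sum_{t\in\T_s(\k)}\chi_j(A_t)\,c_{j-n}(A_t)\Tr(\Lambda^nB_t)+O(q^{-1/2}).$$
The function $c_m$ is a combination of $\chi_0,\dots,\chi_m$ with bounded coefficients. For $n\geq1$ the product $\chi_jc_{j-n}$ does not involve $\chi_0$, so (\ref{E:claim}) applies to that term. For $n=0$, the coefficient of $\chi_0$ in $\chi_jc_j$ is the coefficient of $\alpha^j$ in $c_j(\mathrm{diag}(\alpha,\alpha^{-1}))$. It equals
$$[z^j]\,\frac{\det(1-z\Phi)}{1-z}=\det(1-\Phi),$$
and (\ref{E:claim}) applies to the remaining characters. As $|\T_s(\k)|=q^3+O(q^2)$, we are done.
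\end{proof}

\noindent
\textbf{3.4.} \textit{Approximate projectors.} Let $\bullet$ stand for $abs$ or $irr$. We say that $i\geq1$ is \textit{admissible} if $i\equiv0\pmod w$ in the first case, and if $i\equiv1\pmod w$ in the second. Put $\Psi^{abs}(x)=x$, and choose $\Psi^{irr}\in\Q[x]$ with $\Psi^{irr}(0)=0$ and $\Psi^{irr}(n)=1$ for the integers $1\leq n\leq2^{\mathrm{rk}\,G}$.

\begin{corollary}\label{C:proj}
Let $i$ be admissible. Then $h_i$ vanishes on the orthogonal complement of $\H^\bullet$ in $L^2(\Bun_N(\k))$, and the eigenvalues of $\Psi^\bullet(h_i)$ on $\H^\bullet$ are $1+O(q^{-i/2})$. Moreover $\H^\bullet$ is defined over $\Q$, so that $\Tr(\widetilde T,\H^\bullet)\in\Z$.
\end{corollary}

\begin{proof}
By Lemma~\ref{L:irr}, a parameter is of type $\bullet$ if and only if it is irreducible over $\k_i$. Apply Proposition~\ref{P:key} over $\k_i$, together with Lemma~\ref{L:swan} and (E). For large $i$ the space $\H^\bullet$ is the image of $h_i$, which has a rational matrix.
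\end{proof}

If $\Psi\in\Q[x]$ has no constant term, the image of $\widetilde T\Psi(h_i)$ lies in $\H^\bullet$, hence consists of functions supported on $\mathcal{U}$. Therefore
\begin{equation}\label{E:exact}
\Tr(\widetilde T\Psi(h_i),\H^\bullet)=\Tr(\mathbf{1}_{\mathcal{U}}\,\widetilde T\Psi(h_i)\,\mathbf{1}_{\mathcal{U}}),
\end{equation}
and Lemma~\ref{L:trace} computes the right-hand side.

\section{Counting cuspidal functions}

\noindent
\textbf{4.1.} \textit{Removing a small error.}

\begin{lemma}\label{L:dio}
Let $n(k)$ be integers with $n(k)=\sum_\alpha c_\alpha\alpha^k+O(\theta^k)$, where $0<\theta<1$, the sum is finite, the $c_\alpha$ are algebraic, and the $\alpha$ are Weil numbers of weight $\geq0$. Then $n(k)=\sum_\alpha c_\alpha\alpha^k$ for all large $k$.
\end{lemma}

\begin{proof}
Let $E\subset\mathbb{C}$ be a Galois number field containing all $\alpha$ and $c_\alpha$. Adding terms with $c_\alpha=0$, we may assume that the set of the $\alpha$ is Galois stable. Restricting $k$ to a residue class modulo the number of roots of unity in $E$, we may also assume that no quotient of two distinct $\alpha$ is a root of unity. Let $V$ be a finite set of places, containing the infinite ones, outside which the $\alpha$ are units.

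The subspace theorem \cite[Cor. 7.2.5]{BG} says the following. Given $\varepsilon>0$ and a basis $(L_{v,n})_n$ of linear forms over $E$ for each $v\in V$, the nonzero $V$-integral vectors $x$ with $\prod_{v,n}|L_{v,n}(x)|_v<H(x)^{-\varepsilon}$ lie in finitely many hyperplanes.

We apply it to $x_k=(n(k),(\alpha^k)_\alpha)$, with coordinates $X_0,X_\alpha$. At the finite places we take the coordinate forms. At the infinite place defined by $\rho\in\mathrm{Gal}(E/\Q)$ we replace $X_0$ by $X_0-\sum\rho^{-1}(c_\alpha)X_{\rho^{-1}\alpha}$. By the product formula the double product is $O(\theta^k)$, while $H(x_k)$ grows at most exponentially. So each large $k$ satisfies one of finitely many nontrivial relations $a_0n(k)=\sum a_\alpha\alpha^k$.

If such a relation holds for infinitely many $k$, then $\sum(a_\alpha-a_0c_\alpha)\alpha^k=O(\theta^k)$ for these $k$. But a nonzero nondegenerate sum of this kind, with all $|\alpha|\geq1$, has absolute value at least $e^{-\varepsilon k}$ for any $\varepsilon>0$ and all large $k$ \cite{Ev}. Hence $a_\alpha=a_0c_\alpha$ for all $\alpha$. Then $a_0\neq0$, and the relation is the desired equality.
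\end{proof}

\noindent
\textbf{4.2.} \textit{A congruence.} We say that a statement holds \textit{for good primes} $r$ if it holds for all large primes which split completely in some fixed number field. Congruences are taken modulo a prime of $\overline{\Q}$ above $r$. For finitely many algebraic numbers $c_\alpha,\alpha$ we have
\begin{equation}\label{E:fermat}
\sum c_\alpha\alpha^r\equiv\sum c_\alpha\alpha\qquad\text{for good primes }r.
\end{equation}

\begin{lemma}\label{L:cong}
Fix $s\in S(\F_q)$ and put $n(k)=\Tr(\widetilde T,\H^\bullet(k))$. Then $n(r)\equiv n(1)$ for good primes $r$.
\end{lemma}

\begin{proof}
The value $h_i(\sigma)$ depends only on $\hg_\sigma$, so in this proof we project all parameters to $\hG_{ad}$.

\textit{Step 1: descent.} We claim that there is a finite set $\mathcal{P}$ of parameters of type $\bullet$ over $\F_q$, with Swan conductor at most $C$, which has the following property for all large primes $r$. If $\sigma$ is a parameter of type $\bullet$ over $\F_{q^r}$, with Swan conductor at most $C$, and if $\hg_\sigma$ is invariant under $\mathrm{Gal}(\F_{q^r}/\F_q)$, then $\sigma$ is conjugate to the restriction of an element of $\mathcal{P}$.

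Consider the conjugacy classes of homomorphisms $\bar\sigma:\pi_1(U_{s,\overline{\F}_q})\to\hG_{ad}$ whose adjoint local system is semisimple, Frobenius invariant and of Swan conductor at most $C$. Its constituents are fixed by $\Fr^{(\dim G)!}$, so by (L) there are finitely many such local systems. Each one comes from finitely many classes $\bar\sigma$ \cite{Vi}. Frobenius permutes this finite set of classes. For large $r$, a class fixed by $\Fr^r$ is therefore fixed by $\Fr$.

Let $\bar\sigma$ be a fixed class and $Z$ its centralizer. Choose a Frobenius element $\varphi$ of the Weil group, and set
$$Z^+=\{(x,k)\in\hG_{ad}\times\Z\;|\;x\bar\sigma(\delta)x^{-1}=\bar\sigma(\varphi^k\delta\varphi^{-k})\text{ for all }\delta\}.$$
This is an extension of $\Z$ by $Z$, and its elements of degree $k$ are the extensions of $\bar\sigma$ over $\F_{q^k}$. If one of them is irreducible then $Z^\circ$ is a torus, as in Lemma~\ref{L:irr}. The component of an irreducible extension is then a single $Z^\circ$-conjugacy class. Since $\pi_0(Z)$ is finite, for large $r$ the $r$-th power map is a bijection from the components of degree $1$ to those of degree $r$. If $x^r$ is of type $\bullet$ then so is $x$. We obtain $\mathcal{P}$ by choosing one element in each component of degree $1$ and type $\bullet$, for each $\bar\sigma$.

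\textit{Step 2: an exact projector.} By Proposition~\ref{P:key} there is an admissible $i$ such that $h_i(\sigma_0)\neq0$ for all $\sigma_0\in\mathcal{P}$ and all $\sigma_0$ occurring in $\H^\bullet(1)$. For each of them, purity and the trace formula show that $k\mapsto h_{ik}(\sigma_0)$ has the form $\sum c_\alpha\alpha^k$ with $c_\alpha,\alpha$ algebraic. So we can choose $\Psi\in\Q[x]$ with $\Psi(0)=0$ and $\Psi(h_i(\sigma_0))=1$ for all these $\sigma_0$. Put
$$n'(k)=\Tr(\widetilde T\Psi(h_i),\H^\bullet(k)).$$
Then $n'(1)=n(1)$. By (\ref{E:exact}) and Lemma~\ref{L:trace}, $n'(k)$ is a quotient of two sums of the form $\sum c_\alpha\alpha^k$, with nonvanishing denominator. Hence $n'(r)\equiv n'(1)$ for good $r$, by (\ref{E:fermat}).

\textit{Step 3: Galois orbits.} It remains to see that $n'(r)\equiv n(r)$. Decompose $\H^\bullet(r)$ into eigenspaces for the unramified Hecke operators. On each of them the trace of $\widetilde T$ is an algebraic integer, and the eigenvalue of $\Psi(h_i)$ is integral above $r$ when $r$ is large. The group $\mathrm{Gal}(\F_{q^r}/\F_q)$ permutes the eigenspaces and commutes with $\widetilde T$ and $h_i$. Its orbits of size $r$ contribute $0$ to both sides of the congruence.

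The parameter $\sigma$ of a fixed eigenspace has Galois invariant $\hg_\sigma$, by Chebotarev's theorem. So it is the restriction of some $\sigma_0\in\mathcal{P}$. By (\ref{E:fermat}), the eigenvalue of $\Psi(h_i)$ on this eigenspace is $\Psi(h_{ir}(\sigma_0))\equiv\Psi(h_i(\sigma_0))=1$.
\end{proof}

\noindent
\textbf{4.3.} \textit{Proof of Theorem~\ref{T:main}.} Choose an admissible $i>2(e+c_0)$ and put $f=\Psi^\bullet(h_i)$. It lies in $\mathcal{G}$ if $\bullet=abs$, and in $\mathcal{G}\otimes\Q$ if $\bullet=irr$. By (\ref{E:dim}) and Corollary~\ref{C:proj},
$$\Tr(\widetilde T,\H^\bullet)=\Tr(\widetilde Tf,\H^\bullet)+O(q^{-1/2}).$$
By (\ref{E:exact}) and Lemma~\ref{L:trace}, the function $|G_{D,s}(\k)|\Tr(\widetilde Tf,\H^\bullet)$ is the trace function of a class $\mathcal{R}$ in $K(S)$, resp. $K(S)\otimes\Q$. The group $G_D$ has connected fibres, of dimension $d$ say. So $q^{-d}|G_{D,s}(\k)|$ is the trace function of $1-\eta$, where $\eta\in K(S)$ has negative weights. Let $\widetilde{\mathcal{C}}$ be the part of weight $\geq0$ of
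$$\mathcal{R}(d)\cdot(1+\eta+\eta^2+\cdots).$$
Only finitely many terms contribute to it.

Fix $s\in S(\F_q)$ and let $n(k)$ be as in Lemma~\ref{L:cong}. By construction
$$n(k)=\Tr(\Fr_s^k,\widetilde{\mathcal{C}})+O(q^{-k/2}).$$
The $n(k)$ are integers by Corollary~\ref{C:proj}, so the error vanishes for large $k$ by Lemma~\ref{L:dio}. Lemma~\ref{L:cong} and (\ref{E:fermat}) now give
$$n(1)\equiv n(r)=\Tr(\Fr_s^r,\widetilde{\mathcal{C}})\equiv\Tr(\Fr_s,\widetilde{\mathcal{C}})$$
for infinitely many primes $r$. Thus $n(1)=\Tr(\Fr_s,\widetilde{\mathcal{C}})$. Since $T_g=q^{-e}\widetilde T$, the class $\mathcal{C}^\bullet=\widetilde{\mathcal{C}}(e)$ has the required property.\qed

\vspace{.1in}

\noindent
\textbf{4.4.} \textit{Proof of Corollary~\ref{C:main}.} Suppose that $\sum m_j\alpha_j^k$ is an integer for all $k\geq1$, with distinct $\alpha_j$ and nonzero $m_j$. Inverting a Vandermonde matrix shows that the $\alpha_j^k$ have bounded denominators, so the $\alpha_j$ are algebraic integers. Hence i) is the case $S=\mathrm{Spec}\,\F_q$, $g=1$ of the theorem.

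Let $n(k)\in\Z$ be the multiplicity in ii). Apply the theorem with $S=J$, tensor with the pullback of $\mathcal{L}$ under inversion, and sum over $J$. We find that $|J(\F_{q^k})|\,n(k)$ is an integral combination of $k$-th powers of Weil numbers. Expand $|J(\F_{q^k})|^{-1}$ as in \textbf{4.3} and apply Lemma~\ref{L:dio}. Then $n(k)$ agrees for large $k$ with another such combination $n_1(k)$. The sequence $|J(\F_{q^k})|(n(k)-n_1(k))$ is a combination of powers of nonzero numbers and vanishes for large $k$. So it vanishes for all $k\geq1$.\qed

\vspace{.1in}

\noindent
\textbf{4.5.} \textit{Proof of Proposition~\ref{P:lead}.} We write $q$ for the cardinality of the varying field $\k$. Fix a faithful representation of $G$, and let $E_P$ be the vector bundle associated with $P$. Let $\mathcal{U}_0\subset\Bun_N$ be the open substack where $\mu_{max}(E_P)-\mu_{min}(E_P)\leq c_1$. The constant $c_1$ is chosen, in terms of $G$, so that $\mathcal{U}_0$ meets each of the $|\pi_1(G)|$ components. If $\deg N>c_1$ its points have no automorphisms, and $|\mathcal{U}_0(\k)|=|\pi_1(G)|q^\Delta(1+O(q^{-1/2}))$.

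\textit{Upper bound.} By (H) we need only count isomorphism classes having a Borel reduction of one of finitely many degrees $\nu$, with all $\langle\alpha,\nu\rangle\geq-c$. For given $\nu$ they form a groupoid of mass $O(q^{\Delta-a})$, with automorphism groups of order $O(q^b)$, where
$$a=\sum_{\alpha>0}(\langle\alpha,\nu\rangle+\gamma-1),\qquad b=\sum_{\alpha>0}\max(0,\langle\alpha,\nu\rangle-\deg N+1).$$
The first bound is the dimension of the stack of Borel reductions. The second holds because $h^0(\mathfrak{g}_P(-N))\leq b$ when $\deg N>c+1$. For large $\deg N$, the inequality $b>0$ implies $a>b$. If $b=0$, we use instead that the complement of $\mathcal{U}_0$ is nowhere dense. In both cases there are $O(q^{\Delta-1})$ classes outside $\mathcal{U}_0$.

\textit{Lower bound.} For $P\in\mathcal{U}_0(\k)$ let $\mu_P$ be the spectral measure of the unit vector supported at $P$. By the spectral decomposition \cite[VI]{MW}, it is carried by the Hecke eigenvalues of elements of $\Sigma_{X,N}$. It suffices to show that the parameters with $\z_\sigma\neq0$ have measure $O(q^{-1/2})$.

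Suppose that a rational automorphism $\beta$ of $P$ is trivial along $N$ and has poles of degree less than $\deg N-c_1$ on $E_P$. Then $\beta-1=0$, by comparing slopes. So if $\deg N$ is large, the Hecke operators used below have the same integrals for $\mu_P$ as for the Plancherel measure. For the latter, distinct places are independent, each fixed character of $\hG$ has bounded second moment, and $\Tr(\Fr_v,\hg_\sigma)$ has mean $O(q_v^{-1})$. It follows that
$$a_m(\sigma)=q^{-m}\sum_{x\in U(\k_m)}\Tr(\Fr_x,\hg_\sigma)\quad\text{satisfies}\quad\int|a_m|^2d\mu_P=O(q^{-1})\qquad(1\leq m\leq\dim G).$$

By (L), $\hg_\sigma$ is a sum of twists of pure sheaves, so its summands have real weights. If one weight exceeds $1/2$, then at a given rational point of $U$ some coefficient of the characteristic polynomial of Frobenius has size $\gg q^{1/4}$. This event has measure $O(q^{-1/2})$. Otherwise $a_m(\sigma)=\Tr(\Fr^m,\z_\sigma)+O(q^{-1/4})$, by Lemma~\ref{L:swan}. Frobenius preserves the restriction of the Killing form to $\z_\sigma$, which is nondegenerate, so its determinant is $\pm1$. If $\z_\sigma\neq0$, Newton's identities then give $|a_m(\sigma)|\gg1$ for some $m\leq\dim G$, once $q$ is large. This event has measure $O(q^{-1})$.\qed

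\vspace{.1in}

\noindent
\textbf{4.6.} \textit{Remarks.}

i) By Corollary~\ref{C:proj}, the orthogonal projector onto $\H^{abs}$ is $\lim_n h_{nw}$. Formula (\ref{E:h}) involves only Hecke operators and character sums. It thus defines absolutely cuspidal functions without reference to Galois representations. A definition of this kind is what \cite{BS} lacks for quivers; we do not know whether (\ref{E:h}) has an analogue there.

ii) We prove nothing about cuspidal functions with reducible parameter, and we do not expect Theorem~\ref{T:main} to hold for all of $\H^{cusp}$. Already for $PGSp_4$, whether a Saito--Kurokawa form is cuspidal or residual should depend on the vanishing of a central $L$-value. The whole discrete spectrum is a more plausible candidate. Nor do we construct a natural variety with the given number of points: the class $\mathcal{C}^{abs}$ is only virtual.

\appendix

\section{A uniform bound for Swan conductors}

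\begin{proposition}\label{P:local}
Given $n,d\geq1$ there exist $q_0$ and $C_0$ with the following property. Let $F=\F_q((t))$ with $q\geq q_0$, and let $M$ be a split reductive group. Let $\tau$ be an irreducible smooth representation of $M(F)$ having a nonzero vector fixed by $K_n=\ker(M(\mathcal{O}_F)\to M(\mathcal{O}_F/t^n))$. Let $R$ be the composite of its Genestier--Lafforgue parameter with a $d$-dimensional representation of $\widehat M$. Then $\Sw(R)\leq C_0$.
\end{proposition}

\begin{proof}
In this proof, bounded means bounded in terms of $n$ and $d$.

\textit{Step 1: invariance.} For $m>n$ and $a\in\F_q$, let $\theta$ be the automorphism $t\mapsto t+at^m$ of $F$. It is trivial on $\mathcal{O}_F/t^n$, and $\theta(t)/t\equiv1\pmod{t^n}$. By the Cartan decomposition it preserves every double coset of $K_n$ in $M(F)$. So it fixes the Hecke module $\tau^{K_n}$, and hence $\tau$. By (P) it fixes $R$.

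\textit{Step 2: reduction to characters.} Let $K=\overline{\F}_q((t))$, and let $\Gamma$ be the finite solvable group by which inertia acts in $R$. By Jordan's theorem $\Gamma$ has a normal abelian subgroup of bounded index $c$. The subgroup $A$ generated by the $c$-th powers in $\Gamma$ is characteristic and abelian. It has bounded index, since a finite abelian subgroup of $GL_d$ has at most $d$ generators.

The derived series of $\Gamma/A$, followed by $A$, gives a tower of abelian extensions $K=E_0\subset\dots\subset E_l\subset E_{l+1}$ in which $[E_l:K]$ is bounded. Let $\mathcal{X}_i$ be the set of all characters of $\mathrm{Gal}(E_{i+1}/E_i)$ if $i<l$, and the set of characters occurring in $R|_A$ if $i=l$. These sets have bounded size. By Step 1, every $\overline{\F}_q$-linear extension of every $\theta$ preserves $E_i$ and permutes $\mathcal{X}_i$.

We show below that if $E_i/K$ has bounded different and $q\geq q_0$, then the elements of $\mathcal{X}_i$ have bounded Swan conductor. For $i<l$ the conductor-discriminant formula then bounds the different of $E_{i+1}/K$. By induction we reach $i=l$. On inertia, $R$ is contained in a sum of $d$ representations induced from elements of $\mathcal{X}_l$, so its conductor is bounded.

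\textit{Step 3: moving a character.} Write $E_i=\overline{\F}_q((u))$. Let $e=[E_i:K]$, and let $\delta$ be the valuation of $t'=dt/du$. Suppose that $\chi\in\mathcal{X}_i$ has Swan conductor $b$, large in terms of $e,\delta,n$. Choose $m$ such that $\mu=em-\delta$ satisfies $b+1-e\leq\mu\leq b$. Then $m>n$ and $2\mu-\delta>b$. By Hensel's lemma, $t\mapsto t+at^m$ extends to an automorphism
$$\theta_a:u\mapsto u+at^m/t'+O(u^{2\mu-\delta}).$$

Descend $E_i$ and $\chi$ to a finite field $\k'\supset\F_q$. By class field theory we view $\chi$ as a character of $\k'[[u]]^*$. Let $\psi$ be the composite of $\Tr_{\k'/\F_p}$ with a nontrivial character of $\F_p$. There is an $\omega$ of valuation $-b-1$ such that $\chi(1+x)=\psi(\Res(x\omega\,du))$ whenever $v(x)>b/2$. For every unit $y$ we get
$$\chi(\theta_a(y)/y)=\psi(\Res(a\,\zeta\,dy/y)),\qquad \zeta=\omega t^m/t'=\sum_\nu\zeta_\nu u^\nu .$$
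The right-hand side is a character of $y$ that depends additively on $a$. The series $\zeta$ has a pole of order $b+1-\mu$, which lies between $1$ and $e$. Write this order as $jp^s$ with $p\nmid j$.

Take for $y$ the Artin--Hasse exponential of $xu^j$, with $x\in\k'$. Then $dy/y=j\sum_{r\geq0}x^{p^r}u^{jp^r}du/u$. The character is trivial on all these $y$ only if
$$\sum_{r=0}^s(a\,\zeta_{-jp^r})^{p^{s-r}}=0 .$$
This is a nonzero polynomial in $a$ of degree at most $p^s\leq e$. So there are at least $q/e$ distinct characters $\chi\circ\theta_a$, and they all lie in $\mathcal{X}_i$. This is impossible once $q>e|\mathcal{X}_i|$.
\end{proof}

\begin{thebibliography}{BFHKT}
\small

\bibitem[BLZZ]{BLZZ} R. Beuzart-Plessis, Y. Liu, W. Zhang, X. Zhu, \emph{Isolation of the cuspidal spectrum, with applications to the Gan--Gross--Prasad conjecture}, Ann. of Math. \textbf{194} (2021).

\bibitem[BFHKT]{BFHKT} G. B\"ockle, T. Feng, M. Harris, C. Khare, J. Thorne, \emph{Cyclic base change of cuspidal automorphic representations over function fields}, Compos. Math. \textbf{160} (2024).

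\bibitem[BG]{BG} E. Bombieri, W. Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press (2006).

\bibitem[BS]{BS} T. Bozec, O. Schiffmann, \emph{Counting absolutely cuspidals for quivers}, Math. Z. \textbf{292} (2019).

\bibitem[CX]{CX} L. Cai, B. Xu, \emph{Isolation of the cuspidal spectrum: the function field case}, arXiv:2104.09825.

\bibitem[CZ]{CZ} P. Corvaja, U. Zannier, \emph{On the rational approximations to the powers of an algebraic number}, Acta Math. \textbf{193} (2004).

\bibitem[DHS]{DHS} B. Davison, L. Hennecart, S. Schlegel Mejia, \emph{BPS algebras and generalised Kac--Moody algebras from 2-Calabi--Yau categories}, arXiv:2303.12592.

\bibitem[D1]{Weil} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES \textbf{52} (1980).

\bibitem[D2]{De} P. Deligne, \emph{Comptage de faisceaux $l$-adiques}, Ast\'erisque \textbf{369} (2015).

\bibitem[DF]{DF} P. Deligne, Y. Flicker, \emph{Counting local systems with principal unipotent local monodromy}, Ann. of Math. \textbf{178} (2013).

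\bibitem[Dr]{Dr} V. Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. \textbf{15} (1981).

\bibitem[EK]{EK} H. Esnault, M. Kerz, \emph{A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)}, Acta Math. Vietnam. \textbf{37} (2012).

\bibitem[Ev]{Ev} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences}, Compos. Math. \textbf{53} (1984).

\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[FN]{FN} E. Frenkel, B. C. Ng\^o, \emph{Geometrization of trace formulas}, Bull. Math. Sci. \textbf{1} (2011).

\bibitem[Fu]{Fu} T. Fukayama, \emph{The number of cuspidal representations over a function field and its behavior under base changes}, arXiv:2504.20564.

\bibitem[GL]{GL} A. Genestier, V. Lafforgue, \emph{Chtoucas restreints pour les groupes r\'eductifs et param\'etrisation de Langlands locale}, arXiv:1709.00978.

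\bibitem[Gr]{Gr} B. Gross, \emph{Irreducible cuspidal representations with prescribed local behavior}, Amer. J. Math. \textbf{133} (2011).

\bibitem[Ha]{Ha} G. Harder, \emph{Chevalley groups over function fields and automorphic forms}, Ann. of Math. \textbf{100} (1974).

\bibitem[Ka]{Ka} S. Kato, \emph{Spherical functions and a $q$-analogue of Kostant's weight multiplicity formula}, Invent. Math. \textbf{66} (1982).

\bibitem[Kz]{Kz} N. Katz, \emph{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Stud. \textbf{116} (1988).

\bibitem[Ko]{Ko} M. Kontsevich, \emph{Notes on motives in finite characteristic}, arXiv:math/0702206.

\bibitem[LL]{LL} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002).

\bibitem[VL]{VL} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018).

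\bibitem[La]{La} R. Langlands, \emph{Beyond endoscopy}, in Contributions to automorphic forms, geometry, and number theory, Johns Hopkins Univ. Press (2004).

\bibitem[LH]{LH} S. D. Li-Huerta, \emph{Local-global compatibility over function fields}, arXiv:2301.09711.

\bibitem[LV]{LV} E. Lindenstrauss, A. Venkatesh, \emph{Existence and Weyl's law for spherical cusp forms}, Geom. Funct. Anal. \textbf{17} (2007).

\bibitem[MW]{MW} C. M{\oe}glin, J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press (1995).

\bibitem[SFFK]{QST} W. Sawin, A. Forey, J. Fres\'an, E. Kowalski, \emph{Quantitative sheaf theory}, J. Amer. Math. Soc. \textbf{36} (2023).

\bibitem[Vi]{Vi} E. Vinberg, \emph{On invariants of a set of matrices}, J. Lie Theory \textbf{6} (1996).

\bibitem[Y1]{Y1} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. \textbf{197} (2023).

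\bibitem[Y2]{Y2} H. Yu, \emph{Number of cuspidal automorphic representations and Hitchin's moduli spaces}, arXiv:2110.13858.

\bibitem[Y3]{Y3} H. Yu, \emph{$\ell$-adic local systems and Higgs bundles: the generic case}, arXiv:2304.06637.

\end{thebibliography}
\end{document}
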